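\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}
\newtheorem{cor}{Corollary}
\newtheorem{example}{Example}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{defn}[lemma]{Definition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\F}{\mathcal F}
\newcommand{\G}{\mathcal G}
\newcommand{\X}{\mathcal X}
\newcommand{\Erg}{\mathcal E^*}
\newcommand{\hd}{\dim_{\mathcal H}}
\newcommand{\sD}{\mathsf D}
\newcommand{\ent}{\mathbf h}

\title[A Variational Principle for Affine Systems]{A Variational Principle for Arbitrary Affine Iterated Function Systems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We consider finite or countable systems of invertible affine contractions of $\R^d$, with no assumption of separation, domination, irreducibility or genericity. We prove that the Hausdorff dimension of the Lyapunov regular part of the limit set is the supremum of the dimensions of compactly supported ergodic measures. For a finite system it is enough that the ratios of the exponents converge. Hence oscillation of these ratios, the mechanism found by Das and Simmons, is the only possible cause of a dimension gap. We also obtain a conditional variational principle for the joint level sets of the Lyapunov exponents and countably many Birkhoff averages. The main tool is an entropy identity for contracting processes on nilpotent groups.
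\end{abstract}
\maketitle

\section{Introduction}

Let $\Lambda$ be the limit set of a finite or countable family of uniform contractions of $\R^d$. Every ergodic measure on the symbolic space projects to a measure on $\Lambda$, and the supremum of the dimensions of these projections is a lower bound for $\hd\Lambda$. For conformal maps this bound is sharp. This holds for finite systems regardless of overlaps \cite{FH}, and for countable systems with the open set condition, where compactly supported measures suffice \cite{MU}. Whether this variational principle survives without conformality has been a guiding question in the subject \cite{GP}.

It has mainly been verified in two situations. In the first, the maps preserve the coordinate directions and the cylinders are aligned. This covers the carpets and sponges of Bedford, McMullen, Kenyon and Peres, Lalley and Gatzouras, and Bara\'nski \cite{Be,Mc,KP,LG,Ba}. Reeve \cite{Re} extended the principle to countable, possibly non-linear, planar systems of Lalley--Gatzouras type with finitely many rows. In the second, the dimension attains Falconer's upper bound. This happens for typical translations \cite{Fa,Ka}. It also happens for separated systems whose linear parts are sufficiently irreducible, by B\'ar\'any, Hochman and Rapaport in the plane \cite{BHR}, and by Li, Pan and Zhang, together with Morris and Sert, in all dimensions \cite{LPZ,MS}.

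In general the principle is false. Das and Simmons \cite{DS} found a finite diagonal system in $\R^3$ for which $\hd\Lambda$ exceeds the supremum. The extra dimension is carried by points along which the ratios of the finite time Lyapunov exponents oscillate for ever. This leaves the question of whether the principle can fail for any other reason. Between the aligned systems and the irreducible ones lie all the reducible systems with shears and overlaps, and for these no general dimension formula is available.

In this paper we shall show that there is no other reason. For every affine system, in every dimension, the variational principle holds on the set of points where the ratios of the exponents settle down. In particular it holds on the whole limit set whenever these ratios cannot oscillate.

\begin{example}[Sheared Sponges]\label{ex:shear}
Fix $c_1,\dots,c_d>0$. Take finitely many contractions $x\mapsto A_jx+v_j$, where $A_j$ is lower triangular with diagonal entries $\pm r_j^{c_1},\dots,\pm r_j^{c_d}$ for some $r_j\in(0,1)$. The remaining entries and the translations are arbitrary. Then $\hd\Lambda$ is the supremum of the dimensions of the ergodic measures.
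\end{example}

We shall also treat multifractal level sets. Conditional variational principles are known for aligned carpets \cite{BF,Re}, for typical countable affine systems \cite{KR}, and for Birkhoff or Lyapunov spectra under irreducibility or genericity hypotheses \cite{BJKR,BM}. We shall prove a formula of the shape found in \cite{Re}, for the joint level sets of the Lyapunov exponents and countably many Birkhoff averages, on an arbitrary affine system. We do not treat non-linear maps, and we do not compute the dimension of the set where the ratios oscillate.

\section{Notation and statement of results}

Let $\D$ be a finite or countable digit set.

\begin{defn}[Affine Systems]
An affine system is a family $S_j(x)=A_jx+v_j$, $j\in\D$, with $A_j\in GL_d(\R)$, $\sup_j\|A_j\|<1$ and $\sup_j|v_j|<\infty$.
\end{defn}

For a word $w=j_1\cdots j_n$ we write $S_w=S_{j_1}\circ\cdots\circ S_{j_n}$ and $A_w=A_{j_1}\cdots A_{j_n}$. Let $\sigma$ be the shift on $\Sigma=\D^\N$, let $\Pi(\omega)=\lim_n S_{\omega|n}(0)$, and let $\Lambda=\Pi(\Sigma)$.

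Let $\X$ be the set of non-decreasing vectors in $(0,\infty)^d$. Let $\kappa(w)$ be the vector of the negative logarithms of the singular values of $A_w$, in non-decreasing order. For $\chi\in\X$ put
\[
\Sigma(\chi):=\{\omega:\kappa(\omega|n)/n\to\chi\},\qquad \Sigma_{\rm reg}:=\bigcup_{\chi\in\X}\Sigma(\chi).
\]

\begin{defn}[Steady Sequences]
A clock is a non-decreasing sequence $(n_t)_{t\in\N}$ of positive integers. We call $\omega$ steady, and write $\omega\in\Sigma_{\rm st}$, if $\kappa(\omega|n_t)/t$ converges to a point of $\X$ for some clock. We write $\omega\in\Sigma(\chi,\epsilon)$ if $\limsup_t|\kappa(\omega|n_t)/t-\chi|<\epsilon$ for some clock.
\end{defn}

When $\D$ is finite, $\omega$ is steady exactly when the direction of $\kappa(\omega|n)$ converges.

Let $\Erg$ be the set of compactly supported ergodic measures on $\Sigma$. Each $\mu\in\Erg$ uses finitely many digits and is carried by $\Sigma(\chi(\mu))$ for some $\chi(\mu)\in\X$. Extend $\mu$ to two-sided sequences $a=(a_t)$, and let $\lambda_1<\dots<\lambda_p$ be the distinct coordinates of $\chi(\mu)$. The Oseledets filtration $\R^d=V^0\supset\dots\supset V^p=0$ depends only on $(a_t)_{t\le0}$. Here $V^i$ consists of the vectors which $A_{a_{-n}}\cdots A_{a_0}$ contracts at a rate greater than $\lambda_i$. Write $I$ for mutual information. Feng \cite[Theorems 1.2 and 1.3]{Fe} proved that $\Pi\mu$ is exact dimensional, with dimension
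\begin{equation}\label{LY}
D(\mu)=\sum_{i=1}^p\frac{h_i-h_{i-1}}{\lambda_i},\qquad h_i:=I\big(a_1;\Pi(a_1a_2\cdots)+V^i\,\big|\,(a_t)_{t\le0}\big).
\end{equation}
We put $D^*:=\sup\{D(\mu):\mu\in\Erg\}$.

\begin{theorem}\label{main}
For every affine system,
\[
\hd\Pi(\Sigma_{\rm st})=\hd\Pi(\Sigma_{\rm reg})=D^*.
\]
\end{theorem}

By \cite{DS} one cannot replace $\Sigma_{\rm st}$ by $\Sigma$. However, a small oscillation can only produce a small gap, uniformly over all systems.

\begin{theorem}\label{stable}
For every $\chi\in\X$ and $\eta>0$ there is $\epsilon>0$ such that every affine system on $\R^d$ satisfies $\hd\Pi(\Sigma(\chi,\epsilon))\le D^*+\eta$.
\end{theorem}

\begin{cor}\label{ray}
Suppose that $\D$ is finite and $\chi\in\X$. Suppose that for every word $w$ the negative logarithms of the moduli of the eigenvalues of $A_w$, in non-decreasing order, form a multiple of $\chi$. Then $\hd\Lambda=D^*$.
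\end{cor}

\begin{proof}
Let $c_i$ be the sum of the first $i$ coordinates of $\chi$, divided by the sum of all of them. Every product of the matrices $|\det A_j|^{-c_i}\wedge^iA_j$ has spectral radius one. For a finite set of matrices, the maximal growth rate of the norms of products equals that of their spectral radii \cite{BW}. So products of length $n$ have norm between $1$ and $e^{o(n)}$. Thus every sequence is steady, and Theorem \ref{main} applies.
\end{proof}

This gives Example \ref{ex:shear}.

Given $\varphi:\Sigma\to\R$, put $\varphi^{(n)}=\sum_{i<n}\varphi\circ\sigma^i$. Let $\mathrm{var}_n$ denote the supremum of the oscillations over cylinders of length $n$. We call a Borel function $\varphi$ \emph{tempered} if $\mathrm{var}_1\varphi<\infty$ and $\mathrm{var}_n\varphi^{(n)}=o(n)$. Given tempered functions $(\varphi_k)_{k\in\N}$ and $\alpha\in[-\infty,\infty]^\N$, put
\[
E_\varphi(\alpha,\chi):=\{\omega\in\Sigma(\chi):\varphi_k^{(n)}(\omega)/n\to\alpha_k\text{ for all }k\}.
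\]
Let $B_m(x)=(x-1/m,x+1/m)$ for real $x$, and let $B_m(\pm\infty)=\pm(m,\infty)$. We use the convention $\sup\emptyset=\hd\emptyset=-\infty$.

\begin{theorem}\label{cvp}
For every affine system, and all $\varphi$, $\alpha$ and $\chi\in\X$ as above,
\begin{multline*}
\hd\Pi(E_\varphi(\alpha,\chi))=\lim_{m\to\infty}\sup\Big\{D(\mu):\mu\in\Erg,\ |\chi(\mu)-\chi|<\tfrac1m,\\
\int\varphi_k\,d\mu\in B_m(\alpha_k)\text{ for }k\le m\Big\}.
\end{multline*}
\end{theorem}

\begin{example}[Generic Points]
Let $\D$ be finite, let all the $A_j$ be lower triangular, and let $\mu_0$ be any invariant measure. The exponents of a sequence which is generic for $\mu_0$ are the $\mu_0$-averages of the negative logarithms of the moduli of the diagonal entries. Taking $(\varphi_k)$ dense in $C(\Sigma)$, we find that the generic points project to a set of dimension $\limsup_{\Erg\ni\mu\to\mu_0}D(\mu)$.
\end{example}

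Most of the paper is devoted to the upper bounds. We start from a Frostman measure, cut its sequences at lengths spread over a long logarithmic range, and concatenate the pieces independently. The averaging over lengths plays the same role as the choice of good scales in \cite{Mc,KP,FHu}. The difficulty is that cylinders are thin planks pointing in different directions. The Frostman measure may sit where the planks are far apart, while the new measure sits where they cross. We show that such crossings lose entropy only along the orbits of a unipotent group, and that the new measure has maximal entropy along those orbits. The Frostman measure then cannot do better.

Sections \ref{prelim} and \ref{comm} prove this structural statement. The argument is modelled on the high entropy method of Einsiedler and Katok \cite{EK}, with two distant times in place of a higher rank action. A planar antecedent is the theorem of Hochman and Rapaport that, under their hypotheses, the long direction of the cylinders is a function of the point \cite{HR}. Entropy along fibres is also the source of growth in \cite{Wu,LPTX,LPZ}, by way of sumset estimates which we shall not need. Section \ref{upper} proves the upper bounds. Section \ref{lower} proves the lower bound in Theorem \ref{cvp} by concatenating measures, as in \cite{GR,Re}.

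\section{Preliminary lemmas for the upper bound}\label{prelim}

\subsection{Nilpotent Processes}

Let $N$ be a simply connected nilpotent Lie group whose Lie algebra has a grading $\bigoplus_{w>0}\mathfrak n_w$ by real weights. We identify $N$ with its Lie algebra. Then connected subgroups are linear subspaces, homomorphisms are linear, and Haar measure is Lebesgue measure. Fix an inner product making the grading orthogonal, and let $\delta_t$ act on $\mathfrak n_w$ as $e^{-wt}$. For a graded subgroup $L$ put
\[
|L|:=\sum_ww\dim(L\cap\mathfrak n_w).
\]
Let $L\subset L'$ be graded subgroups and let $L^\perp$ be the orthogonal complement of $L$ in $L'$. Then
\begin{equation}\label{coords}
\text{multiplication } L^\perp\times L\to L'\text{ is a volume preserving bijection,}
\end{equation}
in either order, and it is polynomial with polynomial inverse. Indeed, in each weight it differs from addition by terms involving only lower weights.

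\begin{defn}[Nilpotent Processes]\label{process}
A nilpotent process consists of the following data on an ergodic invertible system $(\Omega,\PP,\theta)$, with $\Omega$ a standard space.
\begin{enumerate}
\item[(i)] Letters $a_t=a_0\circ\theta^t$ in a finite set $\A$, and $\sigma$-algebras $\F_t=\theta^{-t}\F_0$ which increase to the whole $\sigma$-algebra, where $\F_1$ is generated by $\F_0$ and $a_1$.
\item[(ii)] A cocycle $\alpha_t=\alpha_1(\alpha_1\circ\theta)\cdots(\alpha_1\circ\theta^{t-1})$ of graded automorphisms of $N$, where $\alpha_1^{\pm1}$ is bounded and $\F_1$-measurable, and $\|(\alpha_t\delta_{-t})^{\pm1}\|=e^{o(t)}$ almost surely.
\item[(iii)] A random element $X\in N$ with $X=X_t\,\alpha_t(X\circ\theta^t)$, where $X_t$ is $\F_t$-measurable.
\end{enumerate}
It is predictable if there is an $\F_0$-measurable graded automorphism $\beta$, with $\beta^{\pm1}$ bounded, such that $\beta^{-1}\alpha_t(\beta\circ\theta^t)$ is $\F_0$-measurable for all $t\ge0$.
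\end{defn}

An \emph{admissible} subgroup is an $\F_0$-measurable graded subgroup $L$ with $L=\alpha_1(L\circ\theta)$. By ergodicity $|L|$ is constant. We define
\[
h(L):=I(a_1;XL\mid\F_0).
\]
Given $\F_t$, the cosets $XL$ and $(XL)\circ\theta^t$ determine each other. Writing $a_1^t=(a_1,\dots,a_t)$, the chain rule therefore gives $I(a_1^t;XL\mid\F_0)=t\,h(L)$.

\subsection{Entropy Lemmas}

We shall use three standard properties of mutual information. In the first two, $a$ takes values in a fixed finite set.
\begin{enumerate}
\item[(I1)] If $W_j\to W$ in probability, and $W_j$ is determined by $\F_0$ and $O_j$, then $\liminf_j I(a;O_j\mid\F_0)\ge I(a;W\mid\F_0)$.
\item[(I2)] $I(a;O\mid\F_0)$ is uniformly continuous in the joint law, with respect to total variation.
\item[(I3)] $I(W;O\mid\G)\le\log2+I(W;O\mid\G,1_E)$ for every event $E$.
\end{enumerate}
By stationarity (I1) may be applied with $\F_s$ and $a_{s+1}$ in place of $\F_0$ and $a_1$, along any sequence of times $s$. The next lemma is a form of Ruelle's inequality.

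\begin{lemma}\label{ruelle}
If $L\subset L'$ are admissible, then $h(L)-h(L')\le|L'|-|L|$.
\end{lemma}

\begin{proof}
Fix $\epsilon>0$. Choose $l$, independently, uniformly from the image under $\delta_{(1+\epsilon)t}$ of the unit ball of $L^\perp\subset L'$. Put $O=XlL$. For $s<t$, the pair $(\F_s,O)$ determines $(X\circ\theta^s)\alpha_s^{-1}(l)(L\circ\theta^s)$, and $\alpha_s^{-1}(l)\to1$ uniformly in $s$ as $t\to\infty$. By (I1), $I(a_1^t;O\mid\F_0)\ge t\,h(L)-o(t)$. Since $O$ determines $XL'$,
\[
I(a_1^t;O\mid\F_0,XL')\ge t(h(L)-h(L'))-o(t).
\]
On the event $|X|\le R$, and given $XL'$, the point $O$ lies in a subset of $XL'/L$ of bounded volume. Given $X$, it is uniform on a set of volume comparable to $e^{-(1+\epsilon)t(|L'|-|L|)}$, by \eqref{coords}. So by (I3) the left side is at most
\[
(1+\epsilon)t(|L'|-|L|)+O_R(1)+\PP(|X|>R)\,t\log\#\A .
\]
Divide by $t$, and let $t\to\infty$, $R\to\infty$ and $\epsilon\to0$.
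\end{proof}

A measure on a connected nilpotent group, or on a coset of one, is \emph{non-degenerate} if it gives zero mass to every proper algebraic subset. This property passes to products, and to images and pull-backs under surjective homomorphisms. A pull-back is always taken with Haar measure along the kernel.

The next lemma adapts the supporting subgroups of \cite{EK}. Its measurability statement is an instance of Ledrappier's invariance principle \cite{Le}, which we prove directly.

\begin{lemma}\label{support}
For every admissible $L$ there is an admissible $M\subset L$ such that $XM$ is determined by $\F_0$ and $XL$, and the law of $X$ given $(\F_0,XL)$ is almost surely non-degenerate on $XM$. In particular $h(M)=h(L)$.
\end{lemma}

\begin{proof}
Let $\G$ be generated by $\F_0$ and $XL$, so that $\theta^{-t}\G$ is generated by $\G$ and $a_1^t$. Let $\mathcal Z$ be the Zariski closure of the support of the law of $X$ given $\G$, and put $M=X^{-1}\mathcal Z\subset L$.

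Further conditioning shrinks supports, so $\alpha_1(M\circ\theta)\subset M$. Let $\mathcal P_m$ be the space of polynomials of weighted degree at most $m$. It is invariant under translations and graded automorphisms. The dimension of the subspace of $\mathcal P_m$ vanishing on $M$ is monotone along orbits of $\theta$, hence constant. It follows that $\alpha_1(M\circ\theta)=M$, and that this subspace is an invariant subbundle. An invariant subbundle splits along the Oseledets decomposition, which here is the decomposition into homogeneous polynomials. Hence $M$ is invariant under every $\delta_t$.

The set of $x\in\mathcal Z$ for which $x^{-1}\mathcal Z$ is invariant under every $\delta_t$ is algebraic and has full conditional measure. So it is all of $\mathcal Z$. For $x,y\in M$ we therefore have
\[
x\,\delta_t(x^{-1})\,y=x\,\delta_t(x^{-1}\delta_{-t}y)\in M .
\]
Letting $t\to\infty$ gives $xy\in M$. An algebraic subsemigroup is a group, so $M$ is a graded subgroup.

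As for cosets, $I(a_1^t;M\mid\F_0)=t\,I(a_1;M\mid\F_0)$. Record $M$ to within $e^{-\epsilon t}$ in a product of Grassmannians. This record has entropy $O(\epsilon t)$. Since $\alpha_s$ has distortion $e^{o(t)}$ on each $\mathfrak n_w$, the record and $\F_s$ determine $M\circ\theta^s$ to within $o(1)$, for every $s<t$. By (I1) and the chain rule, $I(a_1;M\mid\F_0)=O(\epsilon)$, and hence this information is zero. So $M$ is independent of every $\F_t$ given $\F_0$, which means that it is $\F_0$-measurable.

Finally, let $p_m$ be the largest mass, given $\G$, of the zero set of a polynomial in $\mathcal P_m$ which does not vanish on $\mathcal Z$. The maximum is attained by compactness, so $p_m<1$. Choose a maximising polynomial $q$ in a $\G$-measurable way. On the event $q(X)=0$, martingale convergence gives
\[
p_m\circ\theta^t\ge\PP(q(X)=0\mid\theta^{-t}\G)\to1 .
\]
By recurrence this event is null. Thus $p_m=0$.
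\end{proof}

We call $M$ the \emph{supporting group} of $L$. We write $G$ for the supporting group of $N$. The coset $XG$ is $\F_0$-measurable, and every supporting group lies in $G$.

\section{The entropy identity}\label{comm}

\begin{prop}\label{identity}
Consider a predictable nilpotent process. Let $M$ be the supporting group of an admissible $L$, and let $K$ be the normal closure of $M$ in $G$. Then
\[
h(L)=h(K)+|K|-|M|.
\]
\end{prop}

The idea is that $X$ can be resampled in two ways: within $XM$ at time zero, and within its cylinder at a late time $r$. In a suitable magnification the two operations become independent. The limiting measure is then invariant under their commutators.

Replacing $X$ by $\beta^{-1}X$, we assume that every $\alpha_t$ is $\F_0$-measurable. Throughout this section all laws and informations are conditioned on $\F_0$, and we omit $\F_0$ from the notation.

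\subsection{Choosing a Magnification}

Choose graded isometries $\iota_0:\mathfrak v_0\to M$ and $\iota_1:\mathfrak v_1\to G$ from fixed graded spaces, as Borel functions of $M$ and $G$ respectively. Let $F$ be the free nilpotent Lie group on $\mathfrak v_0\oplus\mathfrak v_1$, of the same step as $N$. For $r\ge0$ let $\Theta_r:F\to G$ be the homomorphism extending $\iota_0$ and $\alpha_r(\iota_1\circ\theta^r)$. It is $\F_0$-measurable, since $G\circ\theta^r=\alpha_r^{-1}G$. We have $\Theta_{r+1}=\Theta_r\phi_r$, where the automorphism $\phi_r=\phi_0\circ\theta^r$ fixes $\mathfrak v_0$ and preserves $\mathfrak v_1$.

Let $F_0$ and $F_1$ be the subgroups generated by $\mathfrak v_0$ and $\mathfrak v_1$. Let $F'$ and $F''$ be the kernels of the retractions of $F$ onto $F_0$ and $F_1$. The group $C=F'\cap F''$ is generated by the commutators of $F_0$ with $F_1$, and $F/C=F_0\times F_1$.

A Lie monomial has a total weight $w$, of which a part $w'$ comes from its letters in $\mathfrak v_1$. On the span of the monomials of type $(w,w')$, the map $\phi_0\cdots\phi_{r-1}$ has all singular values $e^{-w'r+o(r)}$. For $0\le\tau<1$ let $L(\tau)$ be the image under $\Theta_0$ of the span of the monomials with $w'\le\tau w$. These groups are admissible and increase with $\tau$ in finitely many steps. They equal $M$ near $\tau=0$ and $K$ near $\tau=1$. Comparing weights gives the following two facts.
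\begin{enumerate}
\item[(M1)] The product of the non-zero singular values of $\Theta_r$ is
\[
\exp\Big(-r\int_0^1(|G|-|L(\tau)|)\,d\tau+o(r)\Big).
\]
For the induced map $F\to G/K$ it is $\exp(-r(|G|-|K|)+o(r))$.
\item[(M2)] Let $\tau<\tau'<1$ and $s=\lfloor\tau'r\rfloor$. If $l_r\in L(\tau)\circ\theta^s$ is a tight sequence of random elements, then $\alpha_s(l_r)=\Theta_r(\varepsilon_r)$, where $\varepsilon_r\in F''$ tends to $1$ in probability.
\end{enumerate}

Let $u\in F_0$ and $g_0,g_1,\ldots\in F'$ be standard Gaussian vectors, independent of each other and of the process. The maps $\phi_r$ contract $F'$ exponentially along almost every orbit. So there is a convergent product
\[
\gamma_r=\cdots\phi_r\phi_{r+1}(g_{r+2})\,\phi_r(g_{r+1})\,g_r\in F'.
\]
Given $\F_0$, it has finite moments and a bounded, positive, continuous density $f_r=f_0\circ\theta^r$. Put
\[
\zeta_r=\Theta_r(u\gamma_r),\qquad Y_r=X\zeta_r,\qquad Z_r=Y_rK .
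\]
Since $Y_r=Y_{r+1}\Theta_r(g_r)$, both $X,Y_R,\dots,Y_0$ and $X,Z_R,\dots,Z_0$ are Markov chains. Since $\phi_r^{\pm1}$ is bounded, there is a constant $C_0$ such that, for almost every value of the conditioning,
\begin{equation}\label{bounded}
I(g_r;\gamma_r)\le I(g_r;\phi_r(g_{r+1})g_r)\le C_0 .
\end{equation}
Put $i(j)=I(a_1;Z_j)$. By stationarity and (I1),
\begin{equation}\label{ij}
I(a_{t+1};Z_r\mid\F_t)=i(r-t)\quad(0\le t\le r),\qquad i(j)\uparrow h(K).
\end{equation}

\subsection{Commutators}

\begin{lemma}\label{flat}
$I(g_r;Y_r)-I(g_r;Z_r)\to0$ as $r\to\infty$.
\end{lemma}

\begin{proof}
For $y\in XG$ let $\lambda_r^y$ be the pull-back to $F$ of the law of $X$ under $g\mapsto y\Theta_r(g)^{-1}$. Let $\bar\lambda_r^y$ be the pull-back to $F_1$ of the law of $XK$ under $b\mapsto y\Theta_r(b)^{-1}K$. We regard these Radon measures up to scalar multiples. Suppose that a noise $g\in F$ has density $f$ and is independent of $X$. By Bayes' rule, the law of $g$ given $X\Theta_r(g)=y$ is proportional to $f\lambda_r^y$. Likewise, the law of its image in $F_1$ given $yK$ is proportional to $\bar\lambda_r^y$ times the density of that image.

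We shall use two noises, the first being $u\gamma_r$. For each of them the densities are positive, continuous and stationary in $r$. The conditional laws just described have tight averages, so they are tight as random probability measures. Thus every subsequence has a further subsequence along which, for each noise, these conditional laws, the densities and the pair $(\lambda_r^y,\bar\lambda_r^y)$ converge jointly in distribution. It is enough to work along such a subsequence. Write $(\lambda,\bar\lambda)$ for the limit.

The ratio of the densities of the two noises has a distribution independent of $r$. So the two sequences of joint laws are mutually contiguous, and the two limit distributions of $(\lambda,\bar\lambda)$ have the same null sets. We may therefore use either noise to prove an almost sure property of the limit.

\smallskip
\emph{Step 1. In the coordinates $g=ug'$, with $u\in F_0$ and $g'\in F'$, we have $\lambda=\lambda^0\otimes\lambda'$, with $\lambda^0$ non-degenerate.}

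Use the noise $u\gamma_r$. We have $Y_r\to Y_\infty:=X\Theta_0(u)$ in probability. For every finite valued function $\bar u$ of $u$, (I1) gives
\[
I(\bar u;\gamma_r\mid Y_r)=I(\bar u;Y_\infty)-I(\bar u;Y_r)\to0 .
\]
By Pinsker's inequality, the law of $(u,\gamma_r)$ given $Y_r$ is asymptotically a product, and its first factor is asymptotic to the law of $u$ given $Y_\infty$. The latter is non-degenerate by Lemma \ref{support}.

\smallskip
\emph{Step 2. In the coordinates $g=bk$, with $b\in F_1$ and $k\in F''$, we have $\lambda=\bar\lambda\otimes\lambda''$, with $\bar\lambda$ non-degenerate.}

Let $b_r$ be the image of $\gamma_r$ in $F_1$. Use the noise $b_rk$, where $k\in F''$ is a further independent Gaussian. Put $\hat Y_r=X\Theta_r(b_rk)$, so that $\hat Y_rK=Z_r$. Choose $\tau<\tau'<1$ with $L(\tau)=K$, and put $s=\lfloor\tau'r\rfloor$.

Let $b_r^J$ be the image in $F_1$ of the product of the last $J$ factors of $\gamma_r$. For fixed $J$, \eqref{ij} gives
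\begin{equation}\label{indep}
I(a_1^s;b_r^J\mid Z_r)=I(a_1^s;Z_{r+J})-I(a_1^s;Z_r)\le J\big(h(K)-i(r-s)\big)\to0 .
\end{equation}
Next, $X\Theta_r(b_r)=X_s\alpha_s(x)$ with $x$ tight. Factor $x$ by \eqref{coords} with respect to $K\circ\theta^s$, and apply (M2). This gives
\[
\hat Y_r=X^*\Theta_r(k'),\qquad k'=\varepsilon_rk,
\]
where $X^*$ is determined by $a_1^s$ and $Z_r$, and $\varepsilon_r\to1$ does not depend on $k$. Up to $o(1)$ in total variation, $k'$ is independent of the process and of all the $g_j$. Together with \eqref{indep}, this shows that $b_r^J$ is asymptotically independent of $(a_1^s,k')$ given $Z_r$.

Now $\hat Y_r$ is a function of $(a_1^s,k',Z_r)$, and it determines $Z_r$. Hence the law of $(b_r^J,k')$ given $\hat Y_r$ is asymptotically a product, whose first factor is the law of $b_r^J$ given $Z_r$. As $J\to\infty$, $b_r^J$ approximates $b_r$ in probability, uniformly in $r$. The product structure follows.

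The law of $b_r$ given $Z_r$ is an average of its laws given $(\F_r,Z_r)$. These have a distribution independent of $r$, and they are non-degenerate by Lemma \ref{support} applied to $N$. Consider the functional $p\mapsto\sup_qp(|q|<\delta)$ on probability measures, where $q$ ranges over the polynomials of norm one and degree at most $m$. It is convex and lower semicontinuous. It tends to zero with $\delta$, for every $m$, exactly when $p$ is non-degenerate. So non-degeneracy passes to the averages and to their limit.

\smallskip
\emph{Step 3. In the coordinates $g=ubc$, with $c\in C$, we have $\lambda=\lambda^0\otimes\bar\lambda\otimes dc$.}

Disintegrate $\lambda$ over $\lambda^0\otimes\bar\lambda$ into measures $\lambda_{u,b}$ on the cosets of $C$. By Steps 1 and 2 there are Radon measures $m_b$ and $m'_u$ on $C$ such that, almost everywhere,
\begin{equation}\label{twoways}
\lambda_{u,b}=ub\cdot m_b=bu\cdot m'_u .
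\end{equation}
Take almost any $(u_0,b_0,u_1,b_1)$, and put $u=u_1u_0^{-1}$ and $b=b_1b_0^{-1}$. Left multiplication by $u$, $b$, $u^{-1}$ and $b^{-1}$ in turn takes $\lambda_{u_0,b_0}$ to $\lambda_{u_1,b_0}$, $\lambda_{u_1,b_1}$, $\lambda_{u_0,b_1}$ and back to $\lambda_{u_0,b_0}$.

The stabiliser of $\lambda_{u_0,b_0}$ in $C$ is a closed subgroup. So its identity component contains $b^{-1}u^{-1}bu$ for almost all $(u_1,b_1)$ near $(u_0,b_0)$. This is an algebraic condition which holds on a set of positive measure. By non-degeneracy it holds for all $u$ and $b$, and therefore the stabiliser is $C$. Thus $m_b$ and $m'_u$ are multiples of Haar measure, and \eqref{twoways} shows that the multiples are constant.

\smallskip
\emph{Step 4.} By Step 3, the law of $\gamma_r$ given $Y_r$ has a limit proportional to $f(bc)\,d\bar\lambda(b)\,dc$, where $f$ is the limit of $f_r$. The law of $\gamma_r$ given $Z_r$ has the same limit. Given $\gamma_r$, the variable $g_r$ is independent of $Y_r$. Its law depends continuously on $\gamma_r$ in total variation, through a kernel which is stationary in $r$. Hence the laws of $g_r$ given $Y_r$ and given $Z_r$ are asymptotic in total variation.

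Let $\ell_Y$, $\ell_Z$ and $\ell$ be the densities, with respect to the law of $g_r$, of its laws given $Y_r$, $Z_r$ and $\gamma_r$. Under the product measure, $\ell_Y$ and $\ell_Z$ are conditional expectations of $\ell$, and $\|\ell_Y-\ell_Z\|_1\to0$. The distribution of $\ell$ is independent of $r$, and $\ell\log\ell$ is integrable by \eqref{bounded}. So $\ell_Y\log\ell_Y$ and $\ell_Z\log\ell_Z$ are uniformly integrable, and the difference of their integrals tends to zero.
\end{proof}

\begin{proof}[Proof of Proposition \ref{identity}]
Let $\ent$ denote differential entropy, for a given value of $\F_0$. The Markov property gives
\[
I(X;Y_{r+1}\mid Y_r)=I(g_r;\zeta_r)-I(g_r;Y_r)=\EE[\ent(\zeta_r)-\ent(\zeta_{r+1})]-I(g_r;Y_r),
\]
and likewise for $Z_r$ and $\zeta_rK$. The entropy $\ent(\zeta_r)$ differs from the logarithm of the product in (M1) by a tight sequence. Its decrements lie in $[0,C_0]$. The same holds modulo $K$. Summing over $r<R$ and using Lemma \ref{flat}, we obtain
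\begin{equation}\label{gain}
I(X;Y_R\mid Y_0)-I(X;Z_R\mid Z_0)=R\int_0^1(|K|-|L(\tau)|)\,d\tau+o(R).
\end{equation}

Since $X_t^{-1}X\to1$, (I2) gives $I(a_{t+1};Z_0\mid\F_t)\to0$. By \eqref{ij},
\begin{equation}\label{Zlow}
I(X;Z_R\mid Z_0)\ge I(a_1^R;Z_R)-I(a_1^R;Z_0)=R\,h(K)-o(R).
\end{equation}

In the other direction,
\[
I(X;Y_R\mid Y_0)\le I(a_1^R;Y_R)+I(X;Y_R\mid Y_0,\F_R).
\]
The last term is $o(R)$. Indeed, it is at most $C_0R$ whatever the law of $X$. Also $X=X^*\Theta_R(x)$, where $X^*$ is $\F_R$-measurable and $x\in F$ is stationary in $R$. On an event where $x$ is bounded, the information is at most $\ent(xu\gamma_R)-\ent(u\gamma_R)$, which is tight. Now apply (I3), and let the probability of the event tend to one.

For the first term take $\tau<\tau'<1$ and $t=\lfloor\tau'R\rfloor$. Factor $X\circ\theta^t$ by \eqref{coords} and apply (M2). This gives $Y_R=X^*\Theta_R(\varepsilon_Ru\gamma_R)$, where now $X^*$ is determined by $\F_t$ and $XL(\tau)$. Deleting $\varepsilon_R$ changes the joint law by $o(1)$ in total variation. So (I2) gives $I(a_{t+1};Y_R\mid\F_t)\le h(L(\tau))+o(1)$. Summing over $t$,
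\begin{equation}\label{Yup}
I(X;Y_R\mid Y_0)\le R\int_0^1h(L(\tau))\,d\tau+o(R).
\end{equation}

From \eqref{gain}, \eqref{Zlow} and \eqref{Yup},
\[
\int_0^1\big(h(L(\tau))-h(K)-|K|+|L(\tau)|\big)\,d\tau\ge0 .
\]
The integrand is non-positive by Lemma \ref{ruelle}, so it vanishes almost everywhere. Near $\tau=0$ we have $L(\tau)=M$, and $h(M)=h(L)$.
\end{proof}

\section{Proof of the upper bound}\label{upper}

A random word with finitely many values defines, by independent concatenation, a self-affine measure and a vector of Lyapunov exponents.

\begin{prop}\label{key}
Given $\chi\in\X$ and $\eta>0$, there are $\rho\in\N$ and $\epsilon_0>0$ with the following property. Take an affine system, $0<\epsilon\le\epsilon_0$, a set $E\subset\Sigma(\chi,\epsilon)$ with a clock chosen for each element, and $s\ge0$ with $\mathcal H^s(\Pi E)>0$. Then there is a finite set $\mathcal C$ of words such that, for all large $T$, some finite valued random word
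\[
(\omega|n_t)\,c,\qquad\omega\in E,\quad T\le t\le\rho T,\quad c\in\mathcal C,
\]
has Lyapunov vector $(\chi+O(\epsilon))\,\EE t$ and a self-affine measure of dimension at least $s-\eta$.
\end{prop}

Let $\chi_1<\dots<\chi_q$ be the distinct coordinates of $\chi$, and let $d_k$ be the number of coordinates which are at most $\chi_k$. This divides the coordinates of $\R^d$ into $q$ \emph{blocks}. Put $\Delta=\exp(-\operatorname{diag}\chi)$. Fix $\rho$ with $2d\log(\chi_q/\chi_1)<\frac12\min(\eta,1)\log\rho$. Constants $C$, and those implied by $O(\cdot)$, depend only on $\chi$ and $\rho$. We take $\epsilon$ small in terms of these constants, and then $T$ large.

\subsection{Constructing a Measure}

The first lemma is a stable form of the deterministic Oseledets theorem, together with a choice of connecting words of the kind used in \cite{MS}.

\begin{lemma}\label{track}
For each $\omega\in E$ there are an orthogonal matrix $O_\omega$ and a finite set $\mathcal C_\omega$ of words such that, for all large $t$,
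\[
A_{\omega|n_t}=O_\omega\Delta^tB_t,\qquad\|B_t^{\pm1}\|\le e^{C\epsilon t}.
\]
Moreover, for some $c\in\mathcal C_\omega$ the leading principal minors of $B_tA_cO_\omega$ of orders $d_1,\dots,d_q$ have modulus at least $e^{-C\epsilon t}$.
\end{lemma}

\begin{proof}
The singular value decomposition gives such a factorisation with some $O_t$ in place of $O_\omega$. The matrix $A_{\omega|n_t}^{-1}A_{\omega|n_{t+1}}$ has norm at most one, so
\[
\|\Delta^{-t}O_t^{-1}O_{t+1}\Delta^t\|\le e^{C\epsilon t}.
\]
Thus the blocks of $O_t^{-1}O_{t+1}$ below the diagonal are exponentially small, and the flags spanned by the first $d_k$ columns of $O_t$ converge. Choose $O_\omega$ spanning the limit flag.

For large $t$ write $O_\omega^{-1}O_t=l_tp_t$, where $l_t\to1$ is block lower unitriangular and $p_t$ is block upper triangular with $p_t^{\pm1}$ bounded. The matrices $\Delta^{-t}p_t^{\pm1}\Delta^t$ are bounded. So $\|\Delta^{-t}l_t^{-1}l_{t+1}\Delta^t\|\le e^{C\epsilon t}$. Multiplying these unipotent increments from $t$ to infinity gives $\|\Delta^{-t}l_t^{\pm1}\Delta^t\|\le e^{C\epsilon t}$. This proves the first claim.

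Let matrices act on $W=\bigotimes_k\wedge^{d_k}\R^d$, and put $\mathbf e=\bigotimes_ke_1\wedge\dots\wedge e_{d_k}$. Let $W_\omega$ be the span of the vectors $A_cO_\omega\mathbf e$, over all words $c$ including the empty word. Choose $\mathcal C_\omega$ so that the corresponding vectors form a basis. The space $W_\omega$ is invariant under every $A_j$, hence under every $A_j^{-1}$. So it contains $B_t^{-1}\mathbf e$, which is a multiple of $A_{\omega|n_t}^{-1}O_\omega\mathbf e$. The functional $\langle\mathbf e,B_t\,\cdot\,\rangle$ equals one at this vector, whose norm is at most $e^{C\epsilon t}$. Hence it has modulus at least $e^{-C\epsilon t}$ at some basis vector. Its value there is the product of the minors, each of which is at most $e^{C\epsilon t}$.
\end{proof}

Call a number, vector or covector \emph{tame} if its norm is at most $e^{C\epsilon T}$. Call an invertible affine map tame if it and its inverse have tame coefficients.

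After a countable decomposition of $E$, we may assume that $\mathcal C_\omega=\mathcal C$ and that the threshold in Lemma \ref{track} is independent of $\omega$. Divide the orthogonal group into a tame number of very small cells, and keep the $\omega$ for which $O_\omega$ lies in one cell. The bound on the minors of $B_tA_cO_\omega$ then persists when $O_\omega$ is replaced by $O_{\omega'}$, for any remaining $\omega'$. For a suitable cell the projection of the remaining set has $s$-dimensional Hausdorff content at least $e^{-C\epsilon T}$.

Frostman's construction, stopped at a finite scale, applies to arbitrary bounded sets. It gives a finite set $E_T$ of remaining sequences, and a positive probability vector $\nu$ on $E_T$, such that
\begin{equation}\label{frost}
\nu\{\omega:\Pi\omega\in B(x,e^{-r})\}\le e^{-sr+C\epsilon T}\qquad(x\in\R^d,\ 0\le r\le\chi_q\rho T).
\end{equation}
Let $\A=E_T\times\{T,\dots,\rho T\}$. Give the letter $a=(\omega,t)$ probability $c_T\,\nu(\omega)t^{-2}$, where $c_T$ normalises. Associate to $a$ the word $(\omega|n_t)c$ from Lemma \ref{track}, with maps $S_a$ and $A_a$. This is our random word. Let $(a_m)_{m\in\mathbb Z}$ be independent letters, and put $\bar t=\EE t=c_T(\log\rho+o(1))$.

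\subsection{Moving Frames}

For $k<q$ let $u_k(\omega)$ be the wedge of the first $d_k$ columns of $O_\omega$. For $a=(\omega,t)$, the map $\wedge^{d_k}A_a$ is a multiple of
\[
u_k(\omega)\otimes\psi_{a,k}+O(e^{-c_0T}).
\]
Here $c_0>0$ depends only on $\chi$, and $\psi_{a,k}$ is the wedge of the first $d_k$ rows of $B_tA_c$. The covector $\psi_{a,k}$ and all the numbers $1/\psi_{a,k}(u_k(\omega'))$ are tame. So composition with $\wedge^{d_k}A_a$ is a strict contraction of the projective ball of radius $e^{-c_0T/2}$ about any $\psi_{a',k}$, into the corresponding ball about $\psi_{a,k}$.

Iterating along the past, we obtain a flag $V^1\supset\dots\supset V^q=0$ of codimensions $d_k$. It depends only on $(a_m)_{m\le0}$ and satisfies $A_{a_1}(V^k\circ\theta)=V^k$, where $\theta$ is the shift on letters. Let $Q$ be an orthogonal matrix, depending on the past, whose last columns span each $V^k$. The leading minors of $Q^{-1}O_\omega$ of orders $d_k$ have tame reciprocals. Hence $Q^{-1}O_\omega=l_\omega p_\omega$, where $l_\omega$ is block lower unitriangular, $p_\omega$ is block upper triangular, and both are tame.

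Let $U$ be the group of affine maps with block lower unitriangular linear part. Define $P_\omega\in U$ by $P_\omega(x)=Q^{-1}\Pi\omega+l_\omega x$. The matrix $\Delta^{-t}p_\omega\Delta^t$ is tame, and $\Pi\omega=S_{\omega|n_t}(\Pi\sigma^{n_t}\omega)$. Therefore
\begin{equation}\label{frame}
\Phi:=Q^{-1}S_{a_1}(Q\circ\theta)=P_\omega\Delta^t\Psi\qquad\text{when }a_1=(\omega,t),
\end{equation}
with $\Psi$ tame. The linear part of $\Psi$ is block lower triangular, because that of $\Phi$ is.

It follows that the exponents of the $k$th diagonal block are $\chi_k\bar t+O(\epsilon T)$. This is the claim about the Lyapunov vector. It also shows that the Oseledets filtration refines $(V^k)$. From now on we take $Q$ adapted to the whole filtration, which divides the blocks into \emph{fine blocks}.

Let $N$ be the group of affine maps whose linear part is lower unitriangular with respect to the fine blocks. A translation along a fine block is given the exponent of that block as its weight. A linear map between two fine blocks is given the difference of their exponents. Put $\Phi_m=\Phi(\Phi\circ\theta)\cdots(\Phi\circ\theta^{m-1})$, and let $\sD_m$ be the fine block diagonal part of its linear part. Let $\alpha_m$ be conjugation by $\sD_m$, and put $X_m=\Phi_m\sD_m^{-1}$. Since $\alpha_m$ contracts exponentially, $X=\lim X_m$ exists. This is a nilpotent process, and $QX(0)$ is distributed according to our self-affine measure.

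We have $N=U\rtimes U'$, where $U'$ consists of the linear block diagonal elements. Write $X=X^UX'$ accordingly. We have no bound on $X'$, and shall need none. Call an element of $U$ \emph{$t$-small} if it equals $\Delta^tn\Delta^{-t}$ with $n\in U$ tame. Conjugation by the block diagonal part of $\Delta^t\Psi$ contracts $U$ by a factor less than $1/2$. So \eqref{frame} shows first that $X^U$ is always tame, and then that
\begin{equation}\label{small}
P_\omega^{-1}X^U\text{ is $t$-small when }a_1=(\omega,t).
\end{equation}

\begin{lemma}\label{predict}
For every $\delta>0$ there is an ergodic extension of the Bernoulli shift, and a $\sigma$-algebra $\F_0$ containing the past letters, for which the process is predictable and $I(a_1;\F_0)\le\delta$.
\end{lemma}

\begin{proof}
Take a maximal uniformly separated set $\Gamma$, for a left invariant metric, in the group of invertible fine block diagonal matrices. Fix a large $\ell$. Starting from $y_0=1$, define $y_m$ and $\xi_m$ so that
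\begin{equation}\label{round}
\xi_m=y_{m-1}^{-1}(\sD_1\circ\theta^{m-1})\,y_m .
\end{equation}
If $\ell\nmid m$ we require $\xi_m=1$. If $\ell\mid m$ we require that $\xi_m\in\Gamma$ and that $y_m$ lies in a fixed compact set. Then $y_m^{\pm1}$ is bounded, the $\xi_m$ range over a finite set, and $y_m$ is determined by $\xi_1^m$ and $(a_j)_{j\le m}$.

Each fine block has a single exponent. So $\sD_\ell$ differs from a fixed central element by a matrix $g$ with $\EE\log^+\|g^{\pm1}\|=o(\ell)$. Haar volume grows at most polynomially in $\|g^{\pm1}\|$. Hence each $\xi_{j\ell}$ has entropy $o(\ell)$, uniformly in $j$. For large $\ell$ and all $n$ we get
\[
\sum_{m=0}^{n-1}I\big(a_{m+1};(a_j)_{j\le m},\xi_1^n,y_m\big)\le H(\xi_1^n)\le\delta n .
\]

Average the first $n$ shifts of the joint law of $(a,\xi,y)$, and take a weak limit as $n\to\infty$. The limit is stationary. It satisfies \eqref{round}, by Lusin's theorem, because the marginal of $a$ is fixed. Let $\F_0$ be generated by $(a_j)_{j\le0}$, $y_0$ and all the $\xi_m$. By convexity and lower semicontinuity of information, $I(a_1;\F_0)\le\delta$. Condition (i) of Definition \ref{process} follows from \eqref{round}. Invariant sets belong to $\F_0$ modulo null sets, so some ergodic component satisfies the same bound. Finally $y_0^{-1}\sD_my_m=\xi_1\cdots\xi_m$, so we may take $\beta$ to be conjugation by $y_0$.
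\end{proof}

We work in this extension, with $\delta$ as small as we please once $T$ and $\A$ are fixed. Let $L_k$ be the group of $n\in N$ for which the first $k$ blocks of $n(0)$ vanish. It is admissible, and $XL_k$ records the first $k$ blocks of $X(0)$. Let $\lambda_k$ be the largest exponent in the $k$th block, and put $1/\lambda_{q+1}=0$.

\begin{lemma}\label{dimlow}
The self-affine measure has dimension at least
\[
\sum_{k=1}^q\Big(\frac1{\lambda_k}-\frac1{\lambda_{k+1}}\Big)h(L_k).
\]
\end{lemma}

\begin{proof}
Let $O$ be the cube containing $QX(0)$ in a grid of side $e^{-r}$, and fix $\eta'>0$. For $m\le(1-\eta')r/\lambda_k$, apply $\Phi_m^{-1}Q^{-1}=\sD_m^{-1}X_m^{-1}Q^{-1}$ to the centre of $O$. This gives the first $k$ blocks of $(X\circ\theta^m)(0)$ to within $o(1)$. By (I1), $I(a_{m+1};O\mid\F_m)\ge h(L_k)-o(1)$. By the chain rule, $\liminf H(O)/r$ is at least $1-\eta'$ times the stated sum. By exact dimensionality, $H(O)/r$ tends to the dimension.
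\end{proof}

\subsection{Building a Cover}

Write $Q^{-1}\Pi\omega=(x_1,\dots,x_q)$ in blocks. Let $x^{[r]}$ denote the dyadic cube containing $x$ with side in $(e^{-r}/2,e^{-r}]$. Define
\[
\mathsf e_j(r):=\EE\,H_\nu\big(x_j^{[r]}\,\big|\,x_1^{[r]},\dots,x_{j-1}^{[r]}\big),
\]
where the entropy is computed for $\omega\sim\nu$ and the expectation is over $Q$. By \eqref{frost},
\begin{equation}\label{total}
\sum_{j=1}^q\mathsf e_j(r)\ge sr-O(\epsilon T)\qquad(0\le r\le\chi_q\rho T).
\end{equation}
Put $T'=\rho T\chi_1/\chi_q$ and $\bar{\mathsf e}_j=\EE[1_{t\le T'}\,\mathsf e_j(\chi_jt)]$. The next lemma compares the Frostman measure with the self-affine one.

\begin{lemma}\label{cover}
For every $k$, $\ \bar{\mathsf e}_1+\dots+\bar{\mathsf e}_k\le h(L_k)+O(\epsilon T)$.
\end{lemma}

\begin{proof}
Let $M$ and $K$ be the groups of Proposition \ref{identity} for $L=L_k$. Conjugation by $\Delta$ acts diagonally on $N$. A coordinate on which it acts by $e^{-v}$ has weight $\bar tv+O(\epsilon T)$. As $\epsilon$ is small, each weight space lies in a single eigenspace. So $\Delta$ normalises every graded subgroup, $U$ is admissible, and $U'$ has weights $O(\epsilon T)$.

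Put $K^U=K\cap U$ and $M^U=M\cap U$. Let $e^{-J}$, with $J\ge0$, be the determinant of conjugation by $\Delta$ on the quotient of their Lie algebras. Proposition \ref{identity} and Lemma \ref{ruelle} give
\begin{equation}\label{budget}
h(L_k)\ge h(K^U)+\bar tJ-O(\epsilon T).
\end{equation}

Now fix the value of $\F_0$. Outside an event of arbitrarily small probability, the conditional law of $a_1$ is arbitrarily close to its unconditional law. In particular every letter has positive conditional probability. Since $K^U$ is normal in $G$, the group $\hat K=XK^UX^{-1}\subset U$ is now fixed.

For each $\omega\in E_T$ choose a value $R_\omega X'_\omega\in XG$ which $X=X^UX'$ can take when $a_1$ is the longest letter $(\omega,\rho T)$. By \eqref{small}, $P_\omega^{-1}R_\omega$ is $\rho T$-small. Put
\[
K_\omega=R_\omega^{-1}\hat KR_\omega=X'_\omega K^U(X'_\omega)^{-1},\qquad M_\omega=X'_\omega M^U(X'_\omega)^{-1}.
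\]
The element $X'_\omega$ commutes with $\Delta$ and lies in $L_k$. So $M_\omega\subset K_\omega\cap L_k$, both groups are normalised by $\Delta$, and the determinant on the quotient is still $e^{-J}$.

Condition also on the second coordinate $t\le T'$ of $a_1=(\omega,t)$. The coset $XK^U$ determines $\hat KX^U$, and $R_\omega^{-1}X^U$ is $t$-small. Let $\omega'$ be the first element of $E_T$ for which $\hat KX^U$ contains $R_{\omega'}$ times a $t$-small element. Then $\omega'$ is determined by $XK^U$. There is a $t$-small element $\varepsilon=\varepsilon(\omega,\omega')$ with $R_\omega\varepsilon\in\hat KR_{\omega'}$.

Choose $m$ uniformly from the unit ball of $M_\omega$. Choose $b$ uniformly from the conjugate by $\Delta^t$ of the unit ball of the orthogonal complement of $M_\omega$ in $K_\omega$. Put
\[
Y=R_\omega\,m\,b\,\varepsilon .
\]
This is a tame element of $\hat KR_{\omega'}$. Given $\omega$ and $\omega'$, it is uniform on a subset of volume at least $e^{-tJ-O(\epsilon T)}$. This follows from \eqref{coords} for the grading of $U$ by $\Delta$. Hence
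\begin{equation}\label{cost}
I(\omega;Y)\le I(\omega;\omega')+I(\omega;Y\mid\omega')\le I(\omega;XK^U)+tJ+O(\epsilon T).
\end{equation}

We claim that $Y$ describes a plank containing the first $k$ blocks of $x=Q^{-1}\Pi\omega$. Indeed $x=P_\omega(0)=R_\omega(z)$, where
\[
|z|\le e^{-\chi_1\rho T+O(\epsilon T)}\le e^{-\chi_qt+O(\epsilon T)} .
\]
We have $Y^{-1}x=\varepsilon^{-1}b^{-1}m^{-1}(z)$, where $m\in L_k$ is bounded, and $b$ and $\varepsilon$ are $t$-small. So for $j\le k$ the $j$th block of $Y^{-1}x$ has norm at most $e^{-\chi_jt+O(\epsilon T)}$. This block is $x_j$ plus an affine function of $x_{<j}=(x_1,\dots,x_{j-1})$, with tame coefficients determined by $Y$. Consequently
\[
H\big(x_j^{[\chi_jt]}\,\big|\,x_{<j}^{[\chi_jt]}\big)\le I\big(Y;x_j^{[\chi_jt]}\,\big|\,x_{<j}^{[\chi_jt]}\big)+O(\epsilon T).
\]
The variable $x_{\le j}^{[\chi_{j+1}t]}$ determines $x_{\le j}^{[\chi_jt]}$. So by the chain rule the informations on the right, for $j\le k$, sum to at most $I(\omega;Y)$.

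Apply \eqref{cost} and average over $t$ and $\F_0$. Since $\A$ is finite, the errors caused by conditioning on $\F_0$ tend to zero with $\delta$. We obtain
\[
\bar{\mathsf e}_1+\dots+\bar{\mathsf e}_k\le h(K^U)+\bar tJ+O(\epsilon T),
\]
and \eqref{budget} finishes the proof.
\end{proof}

\begin{proof}[Proof of Proposition \ref{key}]
Combine Lemmas \ref{dimlow} and \ref{cover} and sum by parts. As $\lambda_j=\chi_j\bar t\,(1+O(\epsilon))$ and $\bar{\mathsf e}_j=O(T)$, the dimension is at least $\sum_j\bar{\mathsf e}_j/(\chi_j\bar t)-O(\epsilon)$. A bounded change in $r$ causes a bounded change in $\mathsf e_j(r)$. So, as $T\to\infty$,
\[
\frac{\bar{\mathsf e}_j}{\chi_j\bar t}=\frac1{\log\rho}\int_{\chi_jT}^{\chi_jT'}\frac{\mathsf e_j(r)}{r^2}\,dr+o(1).
\]
Each of these intervals contains $[\chi_qT,\chi_1T']$. By \eqref{total} the dimension is at least
\[
s\,\frac{\log\rho-2\log(\chi_q/\chi_1)}{\log\rho}-O(\epsilon)-o(1).
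\]
Since $s\le d$, this exceeds $s-\eta$ when $\epsilon$ is small and $T$ is large.
\end{proof}

\subsection{Passing to Ergodic Measures}

Let $w_1,w_2,\dots$ be independent copies of the random word. The measure
\[
\mu=\frac1{\EE|w_1|}\,\EE\sum_{0\le i<|w_1|}\delta_{\sigma^i(w_1w_2\cdots)},
\]
in which $\delta$ denotes a point mass, belongs to $\Erg$. Its projection is a finite combination of invertible affine images of the self-affine measure. So $D(\mu)\ge s-\eta$. Taking $E=\Sigma(\chi,\epsilon_0)$ proves Theorem \ref{stable}.

For each $\eta$, countably many of the open balls $B(\chi,\epsilon_0(\chi,\eta))$ cover $\X$. The corresponding sets $\Sigma(\chi,\epsilon_0)$ cover $\Sigma_{\rm st}$. Hence $\hd\Pi(\Sigma_{\rm st})\le D^*$. Every $\mu\in\Erg$ is carried by $\Sigma_{\rm reg}\subset\Sigma_{\rm st}$, and Theorem \ref{main} follows.

For the upper bound in Theorem \ref{cvp}, fix $m$ and take any $s\ge0$ with $\mathcal H^s(\Pi E_\varphi(\alpha,\chi))>0$. Choose a subset $E$ of the level set, still with $\mathcal H^s(\Pi E)>0$, on which $\varphi_k^{(n)}/n\in B_{2m}(\alpha_k)$ for all $k\le m$ and all $n$ beyond a fixed threshold. Apply Proposition \ref{key} with the clock $n_t=t$. By temperedness, the sum of $\varphi_k$ along $(\omega|t)c$, with any continuation, is $\varphi_k^{(t)}(\omega)+o(t)$. So for small $\epsilon$ and large $T$, the measure $\mu$ satisfies the conditions in the $m$th supremum. Since $\eta$ is arbitrary, that supremum is at least $s$.

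\section{Proof of the lower bound}\label{lower}

Let $s$ be the limit in Theorem \ref{cvp}. We may assume that $s\ne-\infty$. Choose $\mu_m$ from the $m$th family with $D(\mu_m)\to s$, and extend each $\mu_m$ to two-sided sequences. We keep the notation $\chi_k$, $d_k$ and $W$, and pass to subsequences freely.

For large $m$, the Oseledets filtration of $\mu_m$ contains a flag $V_m(a)$ of subspaces $V^k_m(a)$ of codimensions $d_k$. Let $h_{m,k}$ be the corresponding informations in \eqref{LY}. They are bounded, since $D(\mu_m)\le d$. So we may assume that $h_{m,k}\to h_k$. Then \eqref{LY} gives
\begin{equation}\label{s}
s=\sum_{k=1}^q\Big(\frac1{\chi_k}-\frac1{\chi_{k+1}}\Big)h_k,\qquad\text{where }\frac1{\chi_{q+1}}=0 .
\end{equation}

\subsection{Matching the Flags}

Let $U_m(a)$ be the limit of the flags spanned by the $d_k$ leading left singular vectors of $A_{a|n}$, where $a|n=a_1\cdots a_n$. By the Oseledets theorem it is transverse to $V_m(a)$. Each $\wedge^{d_k}A_{a|n}$, divided by its norm, is asymptotically of rank one. So for any flag $V$ transverse to $U_m(a)$, the distance between $A_{a|n}^{-1}V$ and $V_m(\sigma^na)$ tends to zero. Moreover the determinant of the induced map $\R^d/A_{a|n}^{-1}V^k\to\R^d/V^k$ is comparable to $\|\wedge^{d_k}A_{a|n}\|$. Both statements are uniform on compact sets of such $V$.

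Fix a transverse pair in the support of the law of $(U_m,V_m)$. Represent it by $u_m\in W$ and $\psi_m\in W^*$, so that $\psi_m(u_m)\ne0$. There is no infinite subsequence with $\psi_m(u_{m'})=0$ for all $m<m'$. Otherwise the matrix $(\psi_m(u_{m'}))$ would be triangular with non-zero diagonal, and so of infinite rank. By Ramsey's theorem we may therefore assume that $\psi_m(u_{m'})\ne0$ whenever $m<m'$.

Choose compact neighbourhoods $\mathcal U_m$ and $\mathcal V_m$ of the fixed flags, such that every flag in $\mathcal V_{m-1}$ is transverse to every flag in $\mathcal U_m$. Here $\mathcal V_0$ consists of a single flag $V$.

\subsection{Concatenating the Measures}

Write $h(\mu_m)$ for the entropy of $\mu_m$. For each $m$ and $k$ we choose a probability vector $q_{m,k}(\,\cdot\mid v,y)$ on the digits used by $\mu_m$. It depends on a word $v$ of some fixed length $\ell_m$, and on an affine subspace $y$ of codimension $d_k$. By martingale convergence and approximation by continuous functions, we can take it bounded away from zero, uniformly continuous in $y$, and such that
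\[
\Big|\int\log q_{m,k}\big(a_1\mid a_{1-\ell_m}\cdots a_0,\ \Pi(a_1a_2\cdots)+V_m^k(a)\big)\,d\mu_m+h(\mu_m)-h_{m,k}\Big|<\frac1m .
\]

By Egorov's theorem there is a set $\Omega_m\subset\{U_m\in\mathcal U_m\}$ of positive measure on which the following hold uniformly:
\begin{itemize}
\item the two statements above, for flags in $\mathcal V_{m-1}$;
\item the convergence of $\kappa(a|n)/n$;
\item the Shannon--McMillan--Breiman theorem;
\item the ergodic theorem for $\varphi_1,\dots,\varphi_m$ and for the integrands above.
\end{itemize}
Fix a compact neighbourhood $\mathcal V_m'$ of the chosen flag, inside the interior of $\mathcal V_m$. By ergodicity there is $c_m>0$ such that
\[
\Omega_m'=\Omega_m\cap\{V_m\circ\sigma^{n_m}\in\mathcal V_m'\}
\]
has measure at least $c_m$ for arbitrarily large $n_m$. Choose the $n_m$ inductively, each very large compared with its predecessors and with all the other data of the stages up to $m+1$.

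Sample independently from the measures $\mu_m(\,\cdot\mid\Omega'_m)$, and concatenate the first $n_m$ digits of the $m$th sample, for $m=1,2,\dots$. Let $\nu$ be the law of the resulting sequence $\omega$. Let $m(t)$ be the stage containing the digit $\omega_{t+1}$. Write $q^t_k(\,\cdot\mid\omega|t,y)$ for $q_{m(t),k}$ evaluated at the last $\ell_{m(t)}$ digits of $\omega|t$. In the first $\ell_m$ places of stage $m$, use the uniform vector instead.

\begin{lemma}\label{concat}
Every such concatenation $\omega$ lies in $E_\varphi(\alpha,\chi)$. Uniformly in $\omega$, and for every $k$:
\begin{enumerate}
\item[(i)] the inverse of the map $\R^d/A_{\omega|n}^{-1}V^k\to\R^d/V^k$ induced by $A_{\omega|n}$ has norm at most $e^{\chi_kn+o(n)}$;
\item[(ii)] $\log\nu[\omega|n]\le-\sum_{t<n}h(\mu_{m(t)})+o(n)$;
\item[(iii)] $\sum_{t<n}\log q_k^t\big(\omega_{t+1}\mid\omega|t,\ S_{\omega|t}^{-1}(\Pi\omega+V^k)\big)=nh_k-\sum_{t<n}h(\mu_{m(t)})+o(n)$.
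\end{enumerate}
\end{lemma}

\begin{proof}
By the choice of the $n_m$, any error which is bounded in terms of the data of the stages up to $m(n)$, other than their lengths, is $o(n)$. So the Birkhoff limits follow from temperedness and the uniform convergence on $\Omega_m$. Statement (ii) follows in the same way, since $\mu_m(\,\cdot\mid\Omega'_m)\le\mu_m/c_m$.

By induction, $A_{\omega|n}^{-1}V$ lies in $\mathcal V_m$ at the end of stage $m$. Within stage $m$, the subspace
\[
S_{\omega|t}^{-1}(\Pi\omega+V^k)=\Pi\sigma^t\omega+A_{\omega|t}^{-1}V^k
\]
is as close as we please to the corresponding subspace for the sample. The only exceptions are a number of places at either end, and this number is independent of $n_m$. This gives (iii).

Let $\chi^{(j)}$ be the sum of the first $j$ coordinates of $\chi$. Multiplying over the stages, the determinant of the map in (i) has modulus $\exp(-n\chi^{(d_k)}+o(n))$. By submultiplicativity, $\|\wedge^jA_{\omega|n}\|\le\exp(-n\chi^{(j)}+o(n))$ for every $j$. Equality therefore holds at $j=d_k$. As $\log\|\wedge^jA\|$ is concave in $j$, it holds for every $j$, so $\omega\in\Sigma(\chi)$. Dividing $\|\wedge^{d_k-1}A_{\omega|n}\|$ by the determinant gives (i).
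\end{proof}

Fix $\eta>0$, a point $x\in\R^d$ and a large $r$. Put $n=\lfloor(1-\eta)r/\chi_1\rfloor$. For $t<n$ let $k(t)$ be the largest $k$ with $t<(1-\eta)r/\chi_k$. Define a probability vector on words $w$ of length $n$ by
\[
p_x(w)=\prod_{t<n}q^t_{k(t)}\big(w_{t+1}\mid w|t,\ S_{w|t}^{-1}(x+V^{k(t)})\big).
\]
Suppose that $w=\omega|n$, where $\omega$ is a concatenation with $|\Pi\omega-x|\le e^{-r}$. By Lemma \ref{concat}(i), replacing $x$ by $\Pi\omega$ moves each of the subspaces by at most $e^{-\eta r/2}$. By uniform continuity and the choice of the $n_m$, this changes $\log p_x(w)$ by $o(r)$. Apply (iii) on each interval where $k(t)$ is constant, and use (ii) and \eqref{s}. We obtain
\[
\nu[w]\le p_x(w)\exp\Big(-\sum_{t<n}h_{k(t)}+o(r)\Big)=p_x(w)\,e^{-(1-\eta)sr+o(r)} .
\]
Summing over these words gives $\Pi\nu(B(x,e^{-r}))\le e^{-(1-\eta)sr+o(r)}$, uniformly in $x$. By the mass distribution principle, $\hd\Pi(E_\varphi(\alpha,\chi))\ge(1-\eta)s$. Letting $\eta\to0$ completes the proof of Theorem \ref{cvp}.

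\end{document}
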